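\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\on}{\mathrm{on}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\Mux}{\mathrm{Mux}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tvd}[2]{\lVert #1-#2\rVert_{\mathrm{tvd}}}

\title{Multi-Pass Semi-Streaming Lower Bounds for Matching Size\\ without Dense Ruzsa--Szemer\'edi Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

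\begin{document}
\maketitle

\begin{abstract}
Suppose the edges of an $n$-vertex bipartite graph arrive in a stream, and an algorithm with $n\cdot\mathrm{polylog}(n)$ bits of memory has to estimate the \emph{size} of a maximum matching to within a factor $1\pm\eps$, for a constant $\eps>0$. It is known that $O(1/\eps^2)$ passes suffice. Assadi and Sundaresan [FOCS 2023] showed that $\Omega(\log(1/\eps))$ passes are necessary, under the hypothesis that there are Ruzsa--Szemer\'edi graphs with polynomially many induced matchings of linear size.

\medskip
This hypothesis was recently removed for algorithms that must output the edges of the matching. For estimation, the published unconditional bounds still allow one fixed number of passes to suffice for every constant $\eps$.

\medskip
We rule out this possibility. We prove unconditionally that a $p$-pass algorithm needs $n^{1+\Omega(1/\log\log n)}$ space to distinguish graphs with a perfect matching from graphs in which every matching misses an $(O(p))^{-p}$ fraction of the vertices. Semi-streaming estimation therefore takes $\Omega(\log(1/\eps)/\log\log(1/\eps))$ passes.

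\medskip
The proof carries the nested-block method of Assadi, Kol, Saxena, and Yu [FOCS 2020] from sublinear to superlinear space. Its main new ingredient is a graph with two distributions on induced subgraphs that agree on any $K$ vertices, but whose matching numbers differ by a fraction of the vertices that does not depend on $K$.
\end{abstract}

\section{Introduction}

A graph streaming algorithm reads the edges of an $n$-vertex graph in an adversarial order, possibly several times, while keeping a small memory. It is a \emph{semi-streaming} algorithm if it uses $n\cdot\mathrm{polylog}(n)$ bits~\cite{FKMSZ}. Maximum matching is studied in this model in two forms: $(i)$ \emph{finding} an approximately maximum matching, and $(ii)$ \emph{estimating} the size of a maximum matching. An algorithm for the first task also solves the second, so lower bounds for the second are the stronger statements. This paper is about the second task, and mainly about constant accuracy.

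\subsection{Background and Motivation}

In bipartite graphs, a $(1-\eps)$-approximate matching can be found in $O(1/\eps^2)$ passes~\cite{ALT}. Starting with Goel, Kapralov, and Khanna~\cite{GKK}, lower bounds for constant $\eps$ have been built from \emph{Ruzsa--Szemer\'edi (RS) graphs}, whose edges split into $t$ induced matchings of linear size. Fischer et al.~\cite{FLNRRS} constructed such graphs with $t=n^{\Omega(1/\log\log n)}$. For finding a matching, several unconditional bounds are now known. One pass cannot beat the ratio $1/2$~\cite{AJX}, and two passes cannot beat $8/9$~\cite{KN}. Liu, Naidu, Nguyen, and Sundaresan~\cite{LNNS} recently showed that outputting a $(1-\eps)$-approximate matching takes $\Omega(\log(1/\eps))$ passes.

The corresponding results for estimation are weaker.
\begin{enumerate}
\item[$(i)$] Assadi, Khanna, and Li~\cite{AKL} proved a one-pass space bound of $t\cdot n^{1-O(\eps)}$, and Assadi~\cite{A22} proved a two-pass bound. For constant $\eps$, both need the hypothesis $t=n^{\Omega(1)}$ in order to apply to semi-streaming algorithms.
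\item[$(ii)$] Under the same hypothesis, Assadi and Sundaresan~\cite{AS} proved that $\Omega(\log(1/\eps))$ passes are needed. With the graphs of~\cite{FLNRRS}, their theorem gives $\Omega(\log(1/\eps)/\log\log\log n)$ passes for $\eps\le(\log\log n)^{-\Theta(1)}$, and nothing for constant $\eps$. They point out the absence of any unconditional bound in the constant regime.
\item[$(iii)$] The multi-pass bounds of Assadi, Kol, Saxena, and Yu~\cite{AKSY} and of Assadi and N~\cite{AN} are unconditional, but they address $o(n)$ space. Their instances have $O(n)$ edges, so a semi-streaming algorithm can store them whole.
\end{enumerate}
There is a reason for this gap. To defeat an algorithm that finds a matching, it is enough to hide \emph{most} of the useful edges. An estimator may succeed after seeing a vanishing fraction of them. This leaves the following question.
\begin{quote}
\emph{Is there a \textbf{fixed} number of passes in which a semi-streaming algorithm can estimate the maximum matching size to within $1\pm\eps$ for \textbf{every} constant $\eps>0$?}
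\end{quote}

\subsection{Our Contributions}

We show that the answer is no, already for the following promise problem.

\begin{problem}[Gap Perfect Matching]
In $\mathbf{GPM}_{n,\eps}$ the input is a bipartite graph with $n/2$ vertices on each side. Either it has a perfect matching (Yes case), or all its matchings have at most $(1-\eps)n/2$ edges (No case). The task is to decide which case holds.
\end{problem}

\begin{result}\label{res:main}
For every constant $p\ge1$ and $\eps=(10^7p)^{-p}$, any randomized $p$-pass streaming algorithm for $\mathbf{GPM}_{n,\eps}$ needs $n^{1+\Omega(1/\log\log n)}$ space. Hence, for small $\eps$, a semi-streaming algorithm that estimates the maximum matching size to within $1\pm\eps$ needs
\[
\Omega\Big(\frac{\log(1/\eps)}{\log\log(1/\eps)}\Big)\quad\text{passes.}
\]
\end{result}

The hidden constants are absolute. The result also holds for subconstant $\eps\ge(\log n)^{-1/20}$, which reaches the range where the unconditional bound of~\cite{AS} is at least as strong. We do not recover their conditional theorem in full: our number of passes is smaller by a factor $\log\log(1/\eps)$, and our space bound is $n^{1+\Omega(1/\log\log n)}$ where theirs is $n^{1+\Omega(1)}$.

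The lower bound transfers directly to other estimation problems.

\begin{result}\label{res:more}
The same number of passes is needed to estimate the minimum vertex cover size or the maximum independent set size of a bipartite graph, or the value of an assignment problem with costs in $\{1,2\}$.
\end{result}

\subsection{Our Techniques}

We build on the key idea of~\cite{AKSY}. One hides information behind a block of composed random permutations, shows that a protocol learns extremely little about where a single pointer ends, and then nests such blocks so that every level of nesting costs the protocol one round. We also use their hybrid argument, which conditions on the paths of all other pointers, and their entropy estimate for permutations. Using RS graphs to run such a recursion above linear space is due to Assadi and Raz~\cite{AR}, Chen et al.~\cite{CKPSSY}, and Assadi and Sundaresan~\cite{AS}.

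In~\cite{CKPSSY,AS}, weak hiding is amplified to strong hiding by concatenation. This lengthens the augmenting paths, and with the graphs of~\cite{FLNRRS} it forces $\eps=o(1)$. We amplify with a new gadget, the \emph{switch}, whose cost in $\eps$ does not depend on the amount of amplification. In the terminology of Bogdanov, Ishai, Viola, and Williamson~\cite{BIVW}, the switch shows that $K$-wise indistinguishability of vertex subsets does not fool the normalized matching number, however large $K$ is. Pairs of graphs with equal local statistics and different matching numbers were constructed by Kapralov et al.~\cite{KMNT}. Our setting differs in that the graph is fixed and public, and only the vertex subset is hidden.

To analyze the switch we need a product theorem for pointer chasing. We prove one by a short supermartingale argument, in the spirit of the streaming XOR lemma of~\cite{AN} and of Shaltiel's theorem on fair decision trees~\cite{Sha}.

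\section{Technical Overview}

This section is informal and is not used in the proofs. We work with vertex-disjoint paths in directed graphs and convert to matchings at the end. An instance is a directed graph together with a set of deleted vertices, which we call its \emph{key}.

\subsection{The Sampling Obstacle}

An RS graph superimposes $t$ matchings so that the key selects one of them. An algorithm that does not yet know the key can keep only about a $1/t$ fraction of the selected edges. Such a sample is enough for estimation, unless the answer is encoded so that any $K$ hidden bits reveal nothing, where $t^K\gg n$. Earlier proofs use a parity of about $K$ bits, or a product of about $K$ permutations. These are computed by paths of length $\Omega(K)$, so they give $\eps=O(1/K)$. For the graphs of~\cite{FLNRRS} we have $K=\Theta(\log\log n)$.

\subsection{The One-Level Lower Bound}

We replace the parity by a bipartite graph $F$ on $m$ vertices, with one hidden bit per vertex saying whether that vertex is present. The present vertices span a matching of size $\Omega(m)$ when the switch is on, and have a tiny vertex cover when it is off. Any $K$ of the bits have the same joint distribution in the two cases.

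The vertices of $F$ are points in $h$ dimensions. A secret direction $u\in\{\pm1\}^h$ selects a halfspace on the left and an opposite halfspace on the right. Only edges in direction $u$ can cross the gap between them, and $F$ has edges in some directions but not in others. There are $2^{\Omega(h)}$ directions, whereas the presence of a vertex is well approximated by a polynomial in $u$ of degree $O(\sqrt h)$. A dimension count then gives two distributions on directions that no $K\ll\sqrt h$ vertices can tell apart.

Since $F$ is public, an algorithm knows which $m$ bits belong to one switch and could spend its whole memory on them. We prevent this by placing each bit at the end of its own pointer chase of length $p+1$. In $p$ passes, the algorithm then has advantage only $t^{-\Omega(1)}$ on a \emph{prescribed} bit. These advantages multiply over different bits, so its advantage on the state of a switch is $t^{-\Omega(K)}$. This is small enough to sum over all switches.

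\subsection{The Round Elimination Argument}

Given a graph with a key, we replace every vertex by a switch that is off exactly when the vertex is deleted. The pointer chases of the new graph have a key of their own, and the old key stays hidden as long as the algorithm reads the pointers without knowing the new one. We repeat this $p$ times and put the newer levels later in the stream. Each level then costs the algorithm one pass, and costs us a factor $O(p)$ in $\eps$.

\section{Preliminaries and Problem Definition}

\subsection{Notation}

We write $\dist(\cdot)$ for the distribution of a random variable and $\tvd{\mu}{\nu}$ for total variation distance. Standard tools are collected in Appendix~\ref{app:tools}.

\paragraph{Networks.} A \emph{network} $H$ is a loopless directed graph with a set of sources and a set of sinks, which may overlap. Its \emph{value} $\val(H)$ is the largest number of vertex-disjoint source--sink paths, where a path may be a single vertex. By Menger's theorem, this is also the smallest size of a vertex set meeting all source--sink paths. We write $H-R$ for $H$ with the vertices in $R$ deleted.

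\paragraph{Protocols.} An \emph{$(\ell,S)$-protocol} has $\ell$ rounds. In every round the players, in a fixed order, each write $S$ bits on a shared blackboard. A message is a deterministic function of the writer's input and the blackboard. The inputs that produce a given prefix of the transcript form a product set. So independent inputs remain independent given any prefix, and the conditional distribution of a player's input changes only when that player writes. We call this the \emph{rectangle property}.

\paragraph{Parameters.} Throughout, $n$ is a sufficiently large even integer and $p\ge1$ satisfies
\begin{equation}\label{eq:range}
\eps_p:=(10^7p)^{-p}\ge(\log n)^{-1/20}.
\end{equation}
In particular $p\le\log\log n$. All asymptotic statements are uniform in $p$. Let $d$ be the largest even integer with $(2d)^d\le n^{1/4}$, and set
\[
t:=\lceil e^{d/40}\rceil,\qquad N:=\frac{(2d)^d}{4},\qquad K:=\Big\lceil\frac{30\log n}{\log t}\Big\rceil,\qquad k:=p+1,\qquad \lambda:=4\cdot10^5p .
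\]
Then $t=n^{\Theta(1/\log\log n)}$ and $K=\Theta(\log\log n)$.

\subsection{Switches and Multiplexers}

We use two gadgets, both constructed in Section~\ref{sec:gadgets}.

\begin{definition}\label{def:switch}
A \emph{$(K,\eta)$-switch} is a bipartite graph $F$ on vertex set $[m]$, where $w:=m/1024$ is an integer, together with distributions $\mu_\on,\mu_\off$ on sets $X\subseteq[m]$, such that:
\begin{enumerate}
\item[$(i)$] For every $I\subseteq[m]$ with $|I|\le K$, the set $X\cap I$ has the same distribution under $\mu_\on$ and $\mu_\off$.
\item[$(ii)$] Call $X\sim\mu_\on$ \emph{good} if $F[X]$ has a matching of size $w$, and call $X\sim\mu_\off$ \emph{good} if $F[X]$ has a vertex cover of size at most $\eta w$. In both cases $X$ is good with probability at least $1-\exp(-2^{K^2})$.
\end{enumerate}
\end{definition}

\begin{lemma}[Switch]\label{lem:switch}
For every $K\ge1$ and $\eta\in(0,1]$ there is a $(K,\eta)$-switch with $\log m=O(K^4/\eta^8)$.
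\end{lemma}

\begin{lemma}[Multiplexer]\label{lem:mux}
Let $M$ be a multiple of $N^2$. There is a set of $30M$ vertices, with $M$ \emph{entries} and $M$ \emph{exits} indexed by $[M]$, and with subsets $Q_1,\dots,Q_t$, such that the following holds. For any permutations $\pi_1,\dots,\pi_t$ of $[M]$ there is a directed graph $\Mux(\pi_1,\dots,\pi_t)$ on these vertices in which, for every $j$, deleting $Q_j$ leaves a disjoint union of $M$ directed paths, one from entry $x$ to exit $\pi_j(x)$ for each $x\in[M]$.
\end{lemma}

From now on fix a $(K,\eps_p)$-switch as in Lemma~\ref{lem:switch}. By~\eqref{eq:range},
\begin{equation}\label{eq:small}
p\log(\lambda m)=O\big((\log\log n)^5(\log n)^{2/5}\big)=o(\log t).
\end{equation}
Define
\[
W_0:=\Big\lfloor\frac{n}{6(\lambda w)^p}\Big\rfloor,\qquad W_a:=(\lambda w)^aW_0\quad(a\in[p]),\qquad f:=w^pW_0 .
\]
Using~\eqref{eq:small} and $\eps_p\lambda^p=25^{-p}$, we have for $0\le a\le p$
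\begin{equation}\label{eq:sizes}
\max(N^2,t)\le nt^{-1/6}\le W_a\le n/6,\qquad f\ge\frac{n}{12\lambda^p}\ge\eps_pn .
\end{equation}

\subsection{Nested Networks}\label{sec:nested}

\paragraph{The hiding step.} Let $H$ be a network on vertex set $[W]$, where $W\in\{W_0,\dots,W_{p-1}\}$, and let $R\subseteq[W]$ be its key. We define a random network $H'$ with key $R'$. Let $M$ be the least multiple of $N^2$ that is at least $2W$, so that $M\le3W$.

\begin{enumerate}
\item \emph{Tables.} Sample independent uniform permutations $\pi_{c,i,j}$ of $[M]$ for $c\in[m]$, $i\in[k]$ and $j\in[t]$. Call this collection $Y$, and put $\sigma_{c,j}:=\pi_{c,k,j}\circ\dots\circ\pi_{c,1,j}$.

\item \emph{Blocks.} For each $c\in[m]$, \emph{block $c$} consists of the following pieces, in order:
\begin{itemize}
\item $\Mux(\pi_{c,i,1},\dots,\pi_{c,i,t})$ for $i=1,\dots,k$;
\item a layer of $M$ vertices called \emph{gates}, where gate $x$ is both entry $x$ and exit $x$;
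\item $\Mux(\pi_{c,i,1}^{-1},\dots,\pi_{c,i,t}^{-1})$ for $i=k,\dots,1$.
\end{itemize}
An arc joins exit $x$ of each piece to entry $x$ of the next. Write $\mathrm{in}(c,x)$ for entry $x$ of the first piece and $\mathrm{out}(c,x)$ for exit $x$ of the last.

\item \emph{Switches.} For each $v\in[W]$, add sets $\In(v)$ and $\Out(v)$ of $w$ new vertices each. For every edge $cc'$ of $F$, with $c$ on the left, include all arcs of the forms
\[
\In(v)\to\mathrm{in}(c,v),\qquad \mathrm{out}(c,v)\to\mathrm{in}(c',v),\qquad \mathrm{out}(c',v)\to\Out(v).
\]

\item \emph{Old arcs.} For every arc $(u,v)$ of $H$, add all arcs from $\Out(u)$ to $\In(v)$. The sources of $H'$ are the vertices of $\In(v)$ for sources $v$ of $H$. The sinks are the vertices of $\Out(v)$ for sinks $v$.

\item \emph{New key.} Independently for each $v\in[W]$, sample $X_v\sim\mu_\off$ if $v\in R$ and $X_v\sim\mu_\on$ otherwise. Independently for each $c$, sample a uniform $J_c\in[t]$, and define $D_c\in\{0,1\}^M$ by
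\[
D_c(\sigma_{c,J_c}(v)):=\mathbf 1[c\in X_v]\qquad\text{for }v\in[W],
\]
with independent uniform bits in the other $M-W$ positions. Inside block $c$, the key $R'$ consists of the set $Q_{J_c}$ of every multiplexer and the gates $x$ with $D_c(x)=0$. It has no other vertices.
\end{enumerate}
The number of vertices is $2wW+m(60k+1)M\le(2+3072\cdot121p)wW\le\lambda wW$. We add isolated vertices to make it exactly $\lambda wW$, and number the vertices in a fixed way. The network $H'$ does not depend on $R$, and the pair $(Y,R')$ does not depend on the arcs of $H$.

\begin{lemma}\label{lem:value}
If all the sets $X_v$ are good, then
\[
w\cdot\val(H-R)\le\val(H'-R')\le w\cdot\val(H-R)+\eps_pwW .
\]
\end{lemma}
\begin{proof}
Once the copies of $Q_{J_c}$ are deleted, block $c$ is a disjoint union of $M$ paths. The path $P(c,x)$ that starts at $\mathrm{in}(c,x)$ passes through gate $\sigma_{c,J_c}(x)$ and ends at $\mathrm{out}(c,x)$. For $v\in[W]$, this gate survives on $P(c,v)$ exactly when $c\in X_v$. Hence every source--sink path of $H'-R'$ follows a source--sink walk of $H$, and it crosses each vertex $v$ of that walk by a route
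\[
\In(v)\to P(c,v)\to P(c',v)\to\Out(v),\qquad\text{where $cc'$ is an edge of }F[X_v].
\]

For $v\notin R$, a matching of size $w$ in $F[X_v]$ gives $w$ disjoint routes across $v$. These can be joined along any path of $H-R$, which proves the lower bound.

For the upper bound, let $T$ be a set of $\val(H-R)$ vertices meeting all source--sink paths of $H-R$. Every source--sink walk of $H$ meets $T\cup R$. Take $\In(v)$ for each $v\in T$. For each $v\in R$, take the vertices $\mathrm{in}(c,v)$ with $c$ in a minimum vertex cover of $F[X_v]$. These at most $w|T|+\eps_pwW$ vertices meet every source--sink path of $H'-R'$.
\end{proof}

\paragraph{The hard distributions.} Let $H_0$ have $W_0$ isolated vertices, each both a source and a sink. Let $R_0=\emptyset$ in the \emph{Yes distribution} and $R_0=[W_0]$ in the \emph{No distribution}. For $a=1,\dots,p$, apply the hiding step to $(H_{a-1},R_{a-1})$ with fresh randomness. This gives the tables $Y_a$ of \emph{level $a$} and the pair $(H_a,R_a)$. The network $H_p$ has $W_p$ vertices, $f$ sources and $f$ sinks.

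\begin{problem}[Nested Key Testing]\label{prob:nested}
Each level has $mk$ players, and its player $(c,i)$ holds $(\pi_{c,i,j})_{j\in[t]}$. One more player, the \emph{key holder}, holds $R_p$. In every round, the levels speak in the order $1,\dots,p$, and the key holder speaks last. Within a level, for $c=1,\dots,m$ in turn, the players $(c,k),(c,k-1),\dots,(c,1)$ speak in this order. The goal is to distinguish the Yes distribution from the No distribution.
\end{problem}

\subsection{Main Result}

\begin{theorem}\label{thm:nested}
For every $(p,S)$-protocol for Problem~\ref{prob:nested} with $S\le nt^{1/3}$, the distributions of the transcript in the Yes and No cases are at total variation distance at most $1/n$.
\end{theorem}

The proof rests on two lemmas. The first says that one level hides the old key, even if the new key is published after its players finish. It is proved in Section~\ref{sec:one}.

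\begin{lemma}[One level]\label{lem:one}
Consider one hiding step and a $(p,S)$-protocol among its $mk$ players, with $S\le nt^{1/3}$ and transcript $\Pi$. For any two choices of $R\subseteq[W]$, the two distributions of $(\Pi,R')$ are at total variation distance at most $n^{-2}$.
\end{lemma}

For the second lemma, fix $S\le nt^{1/3}$. For $0\le a\le p$ and $R\subseteq[W_a]$, let $\mathcal D_a(R)$ be the distribution of $(Y_{a+1},\dots,Y_p,R_p)$ when the construction is continued from $R_a=R$. Consider $(p-a,S)$-protocols among the players of levels $a+1,\dots,p$ and the key holder. Let $\gamma_a$ be the largest total variation distance between the transcripts under $\mathcal D_a(R)$ and $\mathcal D_a(\tilde R)$, over all such protocols and all $R,\tilde R$. Section~\ref{sec:multi} derives the following from Lemma~\ref{lem:one}.

\begin{lemma}[Round elimination]\label{lem:multi}
For every $a\in[p]$ we have $\gamma_{a-1}\le2\gamma_a+n^{-2}$.
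\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:nested}, assuming Lemma~\ref{lem:multi}]
A protocol with no rounds has an empty transcript, so $\gamma_p=0$. Hence $\gamma_0\le2^pn^{-2}\le1/n$.
\end{proof}

\subsection{The Proof of Result~\ref{res:main}}

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0>0$ such that, for all sufficiently large even $n$ and all $p$ satisfying~\eqref{eq:range}, every randomized $p$-pass streaming algorithm that solves $\mathbf{GPM}_{n,\eps_p}$ with probability at least $2/3$ uses more than $n^{1+c_0/\log\log n}$ bits of space.
\end{theorem}
\begin{proof}
\emph{The graph.} We turn $(H_p,R_p)$ into a bipartite graph $G$. Each vertex $v$ of $H_p$ gives left vertices $v^+,v^L$ and right vertices $v^-,v^R$. Each source $v$ gives a further left vertex $v^{\mathrm{src}}$, and each sink $v$ gives a further right vertex $v^{\mathrm{snk}}$. The edges are:
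\begin{itemize}
\item $v^+v^-$ for every vertex $v$, and $u^+v^-$ for every arc $(u,v)$;
\item $v^{\mathrm{src}}v^-$ for every source $v$, and $v^+v^{\mathrm{snk}}$ for every sink $v$;
\item the \emph{key edges}: $v^+v^R$ and $v^Lv^-$ if $v\in R_p$, and $v^Lv^R$ if $v\notin R_p$.
\end{itemize}
This uses $4W_p+2f\le n$ vertices. We add isolated edges to reach exactly $n$.

The key edges are disjoint and each has an endpoint of degree one, so some maximum matching contains all of them. Remove their endpoints and the isolated edges. In the remaining graph, the augmenting paths of the matching $\{v^+v^-:v\notin R_p\}$ correspond to the source--sink paths of $H_p-R_p$, and this correspondence preserves disjointness. The key edges and this matching have $2W_p$ edges in total. So the maximum matching size of $G$ is
\[
2W_p+\val(H_p-R_p)+\frac{n-4W_p-2f}{2}=\frac n2-f+\val(H_p-R_p).
\]

\emph{The gap.} The construction samples at most $n$ sets $X_v$. All are good with probability at least $1-n\exp(-2^{K^2})=1-o(1)$. Assume this, and apply Lemma~\ref{lem:value} at each level. In the Yes case, $\val(H_p-R_p)\ge w^pW_0=f$, so $G$ has a perfect matching. In the No case,
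\[
\val(H_p-R_p)\le\sum_{a=1}^p w^{p-a}\cdot\eps_pwW_{a-1}=\eps_pf\sum_{a=1}^p\lambda^{a-1}\le\eps_p\lambda^pf\le\frac f2 .
\]
By~\eqref{eq:sizes}, every matching then has at most $(1-\eps_p)n/2$ edges.

\emph{The simulation.} An arc created in a hiding step is fixed in advance, or lies in a multiplexer determined by one player's input, or comes from an arc of the previous network. By induction, the edges of $G$ split into a fixed set and one set per player, determined by that player's input. The key edges belong to the key holder. Give the fixed edges to the first player, and order the stream by the speaking order.

Suppose an algorithm uses $S\le nt^{1/3}$ bits. Once its random bits are fixed, it becomes a $(p,S)$-protocol in which each player writes the current memory state. By Theorem~\ref{thm:nested}, its acceptance probabilities on the two distributions differ by at most $1/n$. Correctness requires a difference of at least $1/3-o(1)$. Hence $S>nt^{1/3}=n^{1+\Omega(1/\log\log n)}$.
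\end{proof}

A $(1\pm\eps)$-estimate solves $\mathbf{GPM}_{n,\eps_p}$ whenever $2\eps\le\eps_p$. For small $\eps$, the largest such $p$ is $\Theta(\log(1/\eps)/\log\log(1/\eps))$, and it satisfies~\eqref{eq:range} if $\eps\ge(\log n)^{-1/20}$. This proves Result~\ref{res:main}.

\section{Construction of the Gadgets}\label{sec:gadgets}

\subsection{The Switch (Lemma~\ref{lem:switch})}

Let $\xi:=\eta/6000$ and $h:=\lceil CK^2/\xi^4\rceil$, where $C$ is a sufficiently large absolute constant.

\paragraph{Two distributions on directions.} By Fact~\ref{fact:code}, there is a set $\mathcal U\subseteq\{\pm1\}^h$ of at least $e^{h/40}$ vectors with $|\ip{u}{u'}|<h/4$ for distinct $u,u'\in\mathcal U$. The number of multilinear monomials of degree at most $h/1000$ is at most $(1000e)^{h/1000}<|\mathcal U|$. So some nonzero function $\alpha:\mathcal U\to\mathbb R$ is orthogonal to all of them, including the constant monomial. The positive and negative parts of $\alpha$ therefore have equal mass. Normalizing them gives distributions $\alpha_\on,\alpha_\off$ with \emph{disjoint} supports such that
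\begin{equation}\label{eq:moments}
\E_{u\sim\alpha_\on}P(u)=\E_{u\sim\alpha_\off}P(u)\qquad\text{for every polynomial $P$ of degree at most }h/1000 .
\end{equation}

\paragraph{The graph.} Each side of $F$ is a copy of $\{\pm1\}^{h\times h}$. Thus $m=2^{h^2+1}$ and $\log m=O(K^4/\eta^8)$. The \emph{position} $x(c)\in\mathbb Z^h$ of a vertex $c$ is its vector of row sums. A left vertex $c$ is adjacent to a right vertex $c'$ if $x(c')=x(c)+2u$ for some $u$ in the support of $\alpha_\on$.

\begin{claim}\label{clm:pairs}
There is a number $\theta$ such that, for every $u\in\{\pm1\}^h$, there are at least $m/640$ disjoint left--right pairs $(c,c')$ with $x(c')=x(c)+2u$ and $\theta-h\le\ip{u}{x(c)}\le\theta$.
\end{claim}
\begin{proof}
Negating rows maps the pairs for one $u$ to the pairs for any other, so we may take $u$ to be the all-ones vector. Let $\omega(x)$ be the fraction of one side that has position $x$. For every $x$ we can form $\frac m2\min(\omega(x),\omega(x+2u))$ pairs, and all these pairs are disjoint.

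Let $b_h$ be the mass function of the binomial distribution with parameters $h$ and $1/2$. For $0\le i\le h+1$,
\[
b_h(i)+b_h(i-1)=2b_{h+1}(i),\qquad b_h(i)-b_h(i-1)=2b_{h+1}(i)\cdot\frac{h+1-2i}{h+1}.
\]
Since $(\sqrt y-\sqrt z)^2\le(y-z)^2/(y+z)$, we get
\[
1-\sum_i\sqrt{b_h(i)b_h(i-1)}=\frac12\sum_i\Big(\sqrt{b_h(i)}-\sqrt{b_h(i-1)}\Big)^2\le\sum_ib_{h+1}(i)\frac{(h+1-2i)^2}{(h+1)^2}=\frac1{h+1}.
\]
The $h$ row sums are independent under $\omega$, so $\sum_x\sqrt{\omega(x)\omega(x+2u)}\ge(1-\frac1{h+1})^h\ge1/e$. By Cauchy--Schwarz and $\sum_x\max(\omega(x),\omega(x+2u))\le2$,
\[
\sum_x\min(\omega(x),\omega(x+2u))\ge\frac1{2e^2}.
\]
Under $\omega$, the quantity $\ip ux$ has mean $0$ and variance $h^2$. By Chebyshev's inequality, the positions with $|\ip ux|\ge6h$ contribute at most $1/36$ to the last sum. Split $[-6h,6h]$ into twelve intervals of length $h$. One of them contributes at least $\frac1{12}(\frac1{2e^2}-\frac1{36})>\frac1{320}$, and we let $\theta$ be its right endpoint.
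\end{proof}

\paragraph{The two distributions.} Define continuous functions $g_L,g_R:\mathbb R\to[0,1]$ by
\[
g_L(s)=\begin{cases}1&s\le\theta\\0&s\ge\theta+h/4,\end{cases}\qquad\qquad
g_R(s)=\begin{cases}0&s\le\theta+3h/4\\1&s\ge\theta+h,\end{cases}
\]
and by linear interpolation in between. Both are $(4/h)$-Lipschitz. Let $B:=h^{3/2}/\xi$. By Fact~\ref{fact:jackson}, each function is within $\xi/2$ on $[-B,B]$ of a polynomial of degree at most $\kappa:=\lceil48\sqrt h/\xi^2\rceil$. Add $\xi/2$ to these polynomials and divide by $1+\xi$. This gives polynomials $q_L,q_R$ that, on $[-B,B]$, take values in $[0,1]$ and are within $\xi$ of $g_L,g_R$. For large $C$ we have $K\kappa\le h/1000$.

Call a vertex $c$ \emph{typical} if $\lVert x(c)\rVert_1\le B$. The average of $\lVert x(c)\rVert_1$ is at most $h^{3/2}$, so at most $\xi m$ vertices are atypical. Write $g_c$ and $q_c$ for the functions belonging to the side of $c$.

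To sample $X\sim\mu_\on$, first sample $u\sim\alpha_\on$. Then put each typical $c$ into $X$ independently with probability $q_c(\ip u{x(c)})$, and leave out all atypical vertices. This is well defined because $|\ip u{x(c)}|\le B$ for typical $c$. Define $\mu_\off$ in the same way from $\alpha_\off$.

\paragraph{Property $(i)$.} If $|I|\le K$, then $\Pr[I\subseteq X\mid u]$ is a polynomial in $u$ of degree at most $K\kappa$. By~\eqref{eq:moments}, $\Pr[I\subseteq X]$ is the same under the two distributions. By inclusion--exclusion, so is the distribution of $X\cap I$.

\paragraph{Property $(ii)$.} Fix $u$. Call $c$ \emph{faulty} if $g_c(\ip u{x(c)})=1$ and $c\notin X$, or if $g_c(\ip u{x(c)})=0$ and $c\in X$. Vertices are faulty independently, and a typical vertex is faulty with probability at most $\xi$. The expected number of faulty vertices is thus at most $2\xi m$. By Hoeffding's inequality, there are at most $3\xi m=\eta m/2000$ of them, except with probability $\exp(-2\xi^2m)$. This probability is at most $\exp(-2^{K^2})$, since $\xi^2m\ge2^{h^2}/h\ge2^h$. Assume that this bound on the number of faulty vertices holds.

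Suppose $u$ is in the support of $\alpha_\on$. The pairs $(c,c')$ of Claim~\ref{clm:pairs} are then edges of $F$. They satisfy $\ip u{x(c)}\le\theta$ and $\ip u{x(c')}=\ip u{x(c)}+2h\ge\theta+h$, so both endpoints lie in $X$ unless one is faulty. This leaves a matching of size at least $m/640-m/2000\ge w$.

Suppose instead that $u$ is in the support of $\alpha_\off$. Every edge $cc'$ has $x(c')-x(c)=2u'$ for some $u'\in\mathcal U\setminus\{u\}$, and so $\ip u{x(c')}-\ip u{x(c)}<h/2$. If both endpoints were in $X$ and neither were faulty, we would have $\ip u{x(c)}<\theta+h/4$ and $\ip u{x(c')}>\theta+3h/4$, a contradiction. So the faulty vertices cover $F[X]$, and there are at most $\eta m/2000\le\eta w$ of them. \qed

\subsection{The Multiplexer (Lemma~\ref{lem:mux})}

We use a version of the RS graph of~\cite{FLNRRS} on a torus. By Fact~\ref{fact:code}, there are $u_1,\dots,u_t\in\{\pm1\}^d$ with $|\ip{u_i}{u_j}|<d/4$ for $i\ne j$. Let $\Gamma:=\mathbb Z_{2d}^d$ and
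\[
P_j:=\{z\in\Gamma:\ip{u_j}z\bmod2d\in[0,d/2)\},\qquad P'_j:=\{z\in\Gamma:\ip{u_j}z\bmod2d\in[d,3d/2)\}.
\]
Adding $u_j$ to $z$ changes $\ip{u_j}z$ by $d$, and adding any other $u_i$ changes it by less than $d/4$. Hence
\begin{equation}\label{eq:induced}
P_j+u_j=P'_j\qquad\text{and}\qquad(P_j+u_i)\cap P'_j=\emptyset\quad\text{for }i\ne j .
\end{equation}
Let $A$ be the quotient of $\Gamma$ by the subgroup of order four generated by $(d/2,0,\dots,0)$, and write $[z]$ for the coset of $z$. Then $|A|=N$. Adding this generator changes $\ip{u_j}z$ by $\pm d/2$. So every coset has exactly one element in $P_j$ and exactly one in $P'_j$.

\paragraph{One stage.} Identify $[M]$ with a product $A\times\Phi$. Suppose first that $\rho_1,\dots,\rho_t$ are permutations such that $\rho_j$ adds $[u_j]$ to the $A$-coordinate of every point. Take four layers of vertices: the entries $A\times\Phi$, two middle layers $\Gamma\times\Phi$, and the exits $A\times\Phi$. These are $10M$ vertices.

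Add an arc from entry $([z],\phi)$ to each vertex $(z,\phi)$ of the first middle layer, and from each vertex $(z,\phi)$ of the second middle layer to exit $([z],\phi)$. Between the middle layers, for every $j$, $z\in P_j$ and $\phi$, add the arc
\[
(z,\phi)\to(z+u_j,\phi'),\qquad\text{where }\rho_j([z],\phi)=([z+u_j],\phi').
\]
Let $Q_j$ consist of the vertices of the first middle layer with $z\notin P_j$ and those of the second with $z\notin P'_j$. After $Q_j$ is deleted, each entry and each exit keeps exactly one arc. By~\eqref{eq:induced}, the surviving middle arcs are exactly those added for $j$. What remains is a disjoint union of $M$ paths realizing $\rho_j$.

\paragraph{Three stages.} For arbitrary $\pi_1,\dots,\pi_t$, identify $[M]$ with $A\times A\times[M/N^2]$. Fix $j$, and let $s_1$ and $s_2$ add $[u_j]$ to the first and the second coordinate, respectively. By Fact~\ref{fact:clos}, we can write $s_1^{-1}\pi_js_1^{-1}=\psi_3\psi_2\psi_1$, where $\psi_1,\psi_3$ preserve the first coordinate and $\psi_2$ preserves the other two. Then
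\[
\pi_j=(s_1\psi_3s_2^{-1})\circ(s_2\psi_2)\circ(\psi_1s_1).
\]
The outer factors add $[u_j]$ to the first coordinate, and the middle factor adds $[u_j]$ to the second. So each of the three families of factors is realized by one stage. Join the stages by arcs from exit $x$ to entry $x$, and let $Q_j$ be the union of their three deletion sets. These sets do not depend on the permutations. \qed

\section{Lower Bound for One Level (Lemma~\ref{lem:one})}\label{sec:one}

We bound the advantage on one hidden bit, then on a set of bits from different blocks, and finally on the whole key.

\subsection{The Bias of a Single Bit}

The \emph{chasing game} of width $L$ has $k=p+1$ players, who speak in the order $k,\dots,1$. Player $i$ holds $\pi_i=(\pi_{i,1},\dots,\pi_{i,t})$, and all $\pi_{i,j}$ are independent uniform permutations of $[L]$. Let $J\in[t]$ be uniform and independent of the inputs. No player sees $J$. Set
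\[
x_0:=1,\qquad x_i:=\pi_{i,J}(x_{i-1})\quad\text{for }i\in[k].
\]
For $b\in\{0,1\}$, let $D^b\in\{0,1\}^L$ have the bit $b$ in position $x_k$ and independent uniform bits elsewhere. The \emph{bias} of a nonempty product set $\mathcal R$ of inputs is
\[
\beta(\mathcal R):=\tvd{\dist(J,D^0\mid\mathcal R)}{\dist(J,D^1\mid\mathcal R)} .
\]
The bias of a transcript is the bias of the set of inputs that produce it.

\begin{lemma}\label{lem:chase}
If $L\ge t$ and $S\le Lt^{1/2}$, then the transcript $\Pi$ of any $(p,S)$-protocol for the chasing game satisfies $\E\beta(\Pi)\le t^{-1/9}$.
\end{lemma}
\begin{proof}
We first show that $x_k$ remains close to the uniform distribution $U$ on $[L]$, by an induction over rounds in the style of Nisan and Wigderson~\cite{NW}. Let $\Pi_i$ be the transcript of the first $i$ rounds. For $0\le i\le p$, put
\[
\delta_i:=\E\tvd{\dist(x_{i+1}\mid\Pi_i,J,\pi_1,\dots,\pi_i)}{U}.
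\]
Clearly $\delta_0=0$. Fix $i\in[p]$. Let $\Sigma$ be the prefix of the transcript that ends with the message of player $i+1$ in round $i$, and define
\[
\Delta_\Sigma(j,x):=\tvd{\dist(\pi_{i+1,j}(x)\mid\Sigma)}{U}\in[0,1].
\]
Player $i+1$ is silent during the rest of round $i$, and $x_i$ is determined by $J,\pi_1,\dots,\pi_i$. The rectangle property therefore gives $\delta_i=\E\Delta_\Sigma(J,x_i)$. Also, player $i$ is silent between the end of round $i-1$ and the end of $\Sigma$, so
\[
\dist(x_i\mid\Sigma,J,\pi_1,\dots,\pi_{i-1})=\dist(x_i\mid\Pi_{i-1},J,\pi_1,\dots,\pi_{i-1}).
\]
This distribution has expected distance $\delta_{i-1}$ from $U$. Since $J$ is independent of $\Sigma$, we obtain
\begin{equation}\label{eq:step}
\delta_i\le\delta_{i-1}+\E_\Sigma\E_{j,x}\Delta_\Sigma(j,x),
\end{equation}
where $j\in[t]$ and $x\in[L]$ are uniform.

The prefix $\Sigma$ has at most $kpS$ bits. By subadditivity of entropy,
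\[
\sum_{j=1}^t\big(\ln L!-\HH(\pi_{i+1,j}\mid\Sigma)\big)\le\HH(\pi_{i+1})-\HH(\pi_{i+1}\mid\Sigma)\le kpS .
\]
Apply Fact~\ref{fact:perm} with $r=\lceil Lt^{-1/4}\rceil$, for each $j$ and each value of $\Sigma$, and average. This gives
\[
\E_{j,x}\big[\ln L-\HH(\pi_{i+1,j}(x)\mid\Sigma)\big]\le\frac{kpS}{tr}+\frac rL\le(kp+2)t^{-1/4}\le4p^2t^{-1/4}.
\]
By Pinsker's and Jensen's inequalities, the last term of~\eqref{eq:step} is at most $2pt^{-1/8}$. Hence $\delta_p\le2p^2t^{-1/8}$. By convexity, the distribution $q:=\dist(x_k\mid\Pi,J)$ satisfies $\E\tvd qU\le2p^2t^{-1/8}$ as well.

Now fix $\Pi$ and $J$. For $y\in\{0,1\}^L$ we have $\Pr[D^0=y]-\Pr[D^1=y]=2^{1-L}\sum_xq(x)(-1)^{y_x}$. With $y$ uniform, the distance between $D^0$ and $D^1$ is thus
\[
\E_y\Big|\sum_xq(x)(-1)^{y_x}\Big|\le\lVert q\rVert_2\le L^{-1/2}+2\tvd qU .
\]
Averaging gives $\E\beta(\Pi)\le t^{-1/2}+4p^2t^{-1/8}$. This is at most $t^{-1/9}$ because $p=t^{o(1)}$.
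\end{proof}

\subsection{Biases in Different Blocks Multiply}

\begin{lemma}\label{lem:product}
Let $L\ge t$ and $S\le Lt^{1/2}$. Suppose the players of $m$ independent chasing games run one joint $(p,S)$-protocol, in which the players of each game speak in the order $k,\dots,1$. Let $\beta_c(\Pi)$ be the bias of the set of inputs of game $c$ that are consistent with the transcript $\Pi$. Then, for every $I\subseteq[m]$,
\[
\E\prod_{c\in I}\beta_c(\Pi)\le t^{-|I|/9}.
\]
\end{lemma}
\begin{proof}
A \emph{state} of one game is a nonempty product set of its inputs, together with the number of messages its players have written so far. Define the \emph{potential} of a state by backward induction. If all $kp$ messages have been written, the potential is the bias of the set. Otherwise, consider any partition of the next speaker's factor into at most $2^S$ parts. It splits the state into new states, and we average their potentials with weights proportional to their sizes. The potential is the maximum of this average over all partitions.

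The maximizing partitions form a $(p,S)$-protocol for a single game. By Lemma~\ref{lem:chase}, the initial state has potential at most $t^{-1/9}$.

Now fix any prefix of the joint transcript. Given this prefix, the inputs are uniform on a product set. The next message partitions the factor of one player of one game into at most $2^S$ parts. By definition, this does not increase the expected potential of that game, and the states of the other games do not change. So the product of the potentials of the games in $I$ is a supermartingale. It starts at a value of at most $t^{-|I|/9}$ and ends at $\prod_{c\in I}\beta_c(\Pi)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:one}}

Since $W\le n$, by the triangle inequality it suffices to prove the bound $n^{-3}$ for two keys that differ in a single vertex $v$. The two experiments then differ only in whether $X_v\sim\mu_\on$ or $X_v\sim\mu_\off$.

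\paragraph{Reduction to chasing games.} Let $Z$ consist of the sets $X_u$ and the points
\[
\pi_{c,i,j}\circ\dots\circ\pi_{c,1,j}(u),\qquad c\in[m],\ i\in[k],\ j\in[t],
\]
for all $u\in[W]\setminus\{v\}$. We include these points for \emph{every} $j$, so that $Z$ is independent of the indices $J_c$. The variable $Z$ has the same distribution in both experiments, so it suffices to bound the distance given each value of $Z$.

Given $Z$, each $\pi_{c,i,j}$ is fixed on $W-1$ points. The remainders are independent uniform bijections between known sets of size $L:=M-W+1>W$. For every $c$ and $j$, relabel the $k+1$ sets of remaining points by $[L]$, giving $v$ the label $1$ in the first set. The protocol becomes a joint protocol for $m$ independent chasing games. By~\eqref{eq:sizes}, we have $L\ge t$ and $S\le nt^{1/3}\le Lt^{1/2}$, so Lemma~\ref{lem:product} applies.

The entries of $D_c$ at the $W-1$ positions $\sigma_{c,J_c}(u)$, for $u\ne v$, are determined by $Z$ and $J_c$. The other $L$ entries form the string $D^{b_c}$ of game $c$, where $b_c:=\mathbf 1[c\in X_v]$. Let $O_c$ be the pair consisting of $J_c$ and this string. Then $R'$ is a function of $Z$ and $O_1,\dots,O_m$, and it is the same function in both experiments.

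\paragraph{Cancellation of the low-order terms.} The transcript $\Pi$ has the same distribution in both experiments and is independent of $X_v$. Fix its value as well. By the rectangle property, $O_1,\dots,O_m$ are independent given $X_v$. The distribution of $O_c$ depends only on $b_c$, and we call it $\nu_c^{b_c}$. By the definition of bias, $\tvd{\nu_c^0}{\nu_c^1}=\beta_c(\Pi)$. Write
\[
\nu_c^b=\bar\nu_c+(-1)^b\zeta_c,\qquad\text{where }\bar\nu_c:=\tfrac12(\nu_c^0+\nu_c^1)\text{ and }\zeta_c:=\tfrac12(\nu_c^0-\nu_c^1).
\]
Then $\lVert\bar\nu_c\rVert_1=1$ and $\lVert\zeta_c\rVert_1=\beta_c(\Pi)$. Expanding the product, the distribution of $(O_1,\dots,O_m)$ is
\[
\sum_{I\subseteq[m]}\E\big[(-1)^{|X_v\cap I|}\big]\cdot\bigotimes_{c\in I}\zeta_c\otimes\bigotimes_{c\notin I}\bar\nu_c .
\]
By Definition~\ref{def:switch}$(i)$, the coefficients with $|I|\le K$ are equal in the two experiments. The others differ by at most $2$. So the distance given $Z$ and $\Pi$ is at most $\sum_{|I|>K}\prod_{c\in I}\beta_c(\Pi)$.

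Finally, average over $\Pi$ and apply Lemma~\ref{lem:product}. By~\eqref{eq:small} we have $mt^{-1/9}\le t^{-1/10}\le1/2$. Hence the distance given $Z$ is at most
\[
\sum_{s>K}\big(mt^{-1/9}\big)^s\le t^{-K/10}\le n^{-3},
\]
by the choice of $K$. \qed

\section{Lower Bound for Multiple Levels (Lemma~\ref{lem:multi})}\label{sec:multi}

Fix $a\in[p]$ and let $\ell:=p-a+1$. Fix an $(\ell,S)$-protocol among the players of levels $a,\dots,p$ and the key holder, and two values $R,\tilde R$ of the key $R_{a-1}$. Call the players of level $a$ \emph{early} and the others \emph{late}. The early players hold $Y_a$, and the late players hold $Z:=(Y_{a+1},\dots,Y_p,R_p)$. Given $(Y_a,R_a)$, the input $Z$ is distributed as $\mathcal D_a(R_a)$.

Let $\Pi^-$ be the transcript up to the point in round $\ell$ where the early players have finished. It contains $\ell$ rounds of the early players and only $\ell-1$ rounds of the late players.

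\paragraph{Step 1: The rest of the transcript reveals no more than $R_a$.} By the rectangle property, an event $\Pi^-=\tau$ has the form $\{Y_a\in\mathcal A_\tau\}\cap\{Z\in\mathcal B_\tau\}$. Hence
\[
\Pr[\Pi^-=\tau,\ R_a=r,\ Z=z]=\Pr[Y_a\in\mathcal A_\tau,\ R_a=r]\cdot\mathcal D_a(r)(z)\cdot\mathbf 1[z\in\mathcal B_\tau].
\]
So, given $(\Pi^-,R_a)=(\tau,r)$, the input $Z$ is distributed as $\mathcal D_a(r)$ conditioned on $\mathcal B_\tau$. This does not depend on $R_{a-1}$. The full transcript is a function of $\Pi^-$ and $Z$. It is therefore enough to bound the distance between the distributions of $(\Pi^-,R_a)$ under $R$ and under $\tilde R$.

\paragraph{Step 2: Replacing the late input.} Define an \emph{ideal} experiment in which $(Y_a,R_a)$ is sampled as before, but the late players receive an independent sample $Z^\circ\sim\mathcal D_a(\emptyset)$.

Fix $(Y_a,R_a)$. The early messages are then functions of the blackboard alone, so the late players can compute them. Thus $\Pi^-$ is a function of the transcript of an $(\ell-1,S)$-protocol among the late players. Their input is distributed as $\mathcal D_a(R_a)$ in the real experiment and as $\mathcal D_a(\emptyset)$ in the ideal one. Since $\ell-1=p-a$, the real and ideal distributions of $(\Pi^-,R_a)$ are within distance $\gamma_a$. This holds both for $R$ and for $\tilde R$.

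\paragraph{Step 3: The ideal experiment.} Now fix $Z^\circ$. The late messages are then functions of the blackboard alone. So $\Pi^-$ is a function of the transcript of an $(\ell,S)$-protocol among the early players, which we may pad to $p$ rounds. By Lemma~\ref{lem:one}, the ideal distributions of $(\Pi^-,R_a)$ under $R$ and under $\tilde R$ are within distance $n^{-2}$.

\medskip
The triangle inequality now gives $\gamma_{a-1}\le2\gamma_a+n^{-2}$. This proves Lemma~\ref{lem:multi} and completes the proofs of Theorems~\ref{thm:nested} and~\ref{thm:main}. \qed

\section{Further Streaming Lower Bounds}

The next theorem is the formal version of Result~\ref{res:more}.

\begin{theorem}
Let $n$ and $p$ be as in Theorem~\ref{thm:main}. A $p$-pass streaming algorithm needs $n^{1+\Omega(1/\log\log n)}$ space to estimate any of the following to within $1\pm\eps_p/3$ with probability at least $2/3$:
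\begin{enumerate}
\item[$(i)$] the minimum size of a vertex cover of a bipartite graph;
\item[$(ii)$] the maximum size of an independent set of a bipartite graph;
\item[$(iii)$] the minimum cost of a perfect matching of $K_{n/2,n/2}$ with costs in $\{1,2\}$, where the stream lists the edges of cost $1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $G$ be an instance of $\mathbf{GPM}_{n,\eps_p}$ with maximum matching size $\mathrm{opt}$. By K\H{o}nig's theorem, the first quantity equals $\mathrm{opt}$ and the second equals $n-\mathrm{opt}$. If the edges of $G$ have cost $1$, the third is $\mathrm{opt}+2(n/2-\mathrm{opt})=n-\mathrm{opt}$. Each quantity is $n/2$ in the Yes case and differs from $n/2$ by at least $\eps_pn/2$ in the No case. An estimate of the stated accuracy separates the two cases, so Theorem~\ref{thm:main} applies.
\end{proof}

\appendix
\section{Standard Tools}\label{app:tools}

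\subsection*{Information Theory}

We measure the Shannon entropy $\HH$ in nats. For a random variable $A$ on $[L]$ and the uniform distribution $U$, Pinsker's inequality reads $\tvd{\dist(A)}U\le\sqrt{(\ln L-\HH(A))/2}$. The next fact is a form of the lemma on high-entropy permutations in~\cite{AKSY}, and we follow their proof.

\begin{fact}\label{fact:perm}
For any random permutation $\rho$ of $[L]$ and any integer $1\le r\le L/2$,
\[
\E_{x\in[L]}\big[\ln L-\HH(\rho(x))\big]\le\frac{\ln L!-\HH(\rho)}r+\frac rL .
\]
\end{fact}
\begin{proof}
For every set $I$ of size $r$, we have $\HH(\rho)\le\sum_{x\in I}\HH(\rho(x))+\ln(L-r)!$. Averaging over $I$ and rearranging gives
\[
r\cdot\E_x\big[\ln L-\HH(\rho(x))\big]\le\ln L!-\HH(\rho)+\sum_{i=0}^{r-1}\ln\frac L{L-i}.
\]
The last sum is at most $\sum_{i<r}2i/L\le r^2/L$.
\end{proof}

\subsection*{Combinatorics and Approximation}

\begin{fact}\label{fact:code}
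For all sufficiently large $d$, there are at least $e^{d/40}$ vectors in $\{\pm1\}^d$ whose pairwise inner products are less than $d/4$ in absolute value.
\end{fact}
\begin{proof}
Choose the vectors greedily. By Hoeffding's inequality, each choice excludes at most a $2e^{-d/32}$ fraction of the cube.
\end{proof}

\begin{fact}[Three-stage routing; see~\cite{Ben}]\label{fact:clos}
Every permutation of a finite product $A\times B$ can be written as $\psi_3\psi_2\psi_1$, where the permutations $\psi_1,\psi_3$ preserve the $A$-coordinate and $\psi_2$ preserves the $B$-coordinate.
\end{fact}
\begin{proof}
For each point, draw an edge from its $A$-coordinate to the $A$-coordinate of its image. This gives a $|B|$-regular bipartite multigraph, which has a proper edge coloring with color set $B$. Let $\psi_1$ replace the $B$-coordinate of each point by its color. Let $\psi_2$ then move the point to the $A$-coordinate of its image, and let $\psi_3$ move it to the image.
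\end{proof}

\begin{fact}[Jackson's theorem; see~\cite{Riv}]\label{fact:jackson}
For every $\Lambda$-Lipschitz function on $[-B,B]$ and every integer $\kappa\ge1$, some polynomial of degree at most $\kappa$ is within $6\Lambda B/\kappa$ of the function on all of $[-B,B]$.
\end{fact}

\end{document}
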